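\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}_p}
\def\bS{\mathbb{S}}
\def\L{\Lambda}
\def\l{\lambda}
\DeclareMathOperator{\frk}{frk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1}\quad\textsl{#2}\par\smallskip\noindent}

\title{The free $p$-rank of almost every product of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

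\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We show that for almost every product of $k$ spheres, the largest rank of an elementary abelian $p$-group acting freely is the number of odd-dimensional factors. No assumption is made about the size of $p$ or the action on homology. The proof uses Milnor operations and the several-variable form of Kronecker's theorem.
\end{abstract}

\section{Introduction}

\subsection{Background}

This paper determines which elementary abelian groups of odd order act freely on a typical product of spheres. We first review what is known, and then state the results and sketch the proof.

Maher and Rubinstein \cite{mr} proved that free actions of $\Z/3$ on $S^3$ are linear, as a step towards classifying the free actions of finite groups on $S^3$. Perelman \cite{perelman} completed that classification. For products of spheres even the first restriction on the group is still conjectural. For a single sphere this restriction is Smith's theorem \cite{smith} that $(\Z/p)^2$ cannot act freely.

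Define the {\sl free $p$-rank} $\frk_p X$ to be the largest $r$ for which $(\Z/p)^r$ acts freely and cellularly on a finite-dimensional CW complex homotopy equivalent to $X$. Throughout the paper
\[ W = S^{n_1}\times\cdots\times S^{n_k}, \qquad n=\max_i n_i, \]
and $k_o$ and $k_e$ are the numbers of odd and even $n_i$. The {\sl rank conjecture} asserts that $\frk_p W\le k$. For odd $p$, linear actions show that $\frk_p W\ge k_o$, and the sharp form of the conjecture (see \cite{hanke}) is
\[ \frk_p W = k_o . \]
The analogue for tori follows from rational homotopy theory \cite{ah}. VandeBogert \cite{vdb} has recently settled the rank conjecture for $p=2$. Table 1 lists the main results.

\begin{table}[ht]
\begin{center}
\begin{tabular}{lll}
Hypothesis & Bound & Reference \\ \hline
$k=1$ & $k$ & Smith \cite{smith} \\
$k=2$ & $k$ & Conner \cite{conner}, Heller \cite{heller} \\
equal $n_i$, trivial action on homology & $k$ & Carlsson \cite{carlsson} \\
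equal $n_i$, $p$ odd & $k$ & Adem, Browder \cite{abr} \\
$n_i$ large, differences bounded & $k$ & Okutan, Yal\c{c}\i n \cite{oy} \\
$p=2$ & $k$ & VandeBogert \cite{vdb} \\
$p>3\dim W$ & $k_o$ & Hanke \cite{hanke}
\end{tabular}
\end{center}
\caption{Upper bounds for the rank of a free action on $W$}
\end{table}

For fixed $p$ and $k$, Hanke's theorem covers finitely many products. We prove the sharp form for almost all of them.

\begin{theorem}\label{main}
Let $p$ be an odd prime and let $k\ge1$. There is a number $N$ with the following property. Suppose that every $n_i\ge N$, and that
\begin{itemize}
\item[\rm(a)] every odd $n_i$ is at least $N n^{1-1/k_o}$;
\item[\rm(b)] either $k_e\le p-2$, or else $|n_i-p(a_1n_1+\cdots+a_kn_k)|\ge N$ for every odd $n_i$ and all integers $a_1,\dots,a_k$ of absolute value at most $N$.
\end{itemize}
Then $\frk_p W=k_o$. More generally, $\frk_p(T^j\times W)=j+k_o$ for every torus $T^j$.
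\end{theorem}

\begin{corollary}\label{cor}
Fix an odd prime $p$ and an integer $k\ge1$.\begin{enumerate}
\item $\frk_pW=k_o$ for a set of $(n_1,\dots,n_k)$ of density one.
\item There is an $\epsilon>0$ such that $\frk_pW=k_o$ if $n$ is large and every $n_i\ge(1-\epsilon)n$.
\item If $k_e\le p-2$, then the conclusion of (2) holds for every fixed $\epsilon<1$.
\end{enumerate}
\end{corollary}

The second theorem allows a fixed extra factor, for example any product of even spheres of small dimension.

\begin{theorem}\label{second}
Let $p$ be odd, let $k\ge 1$, and let $Y$ be a simply connected finite complex whose Euler characteristic is prime to $p$. Then for a set of $(n_1,\dots,n_k)$ of density one, $\frk_p(T^j\times Y\times W)=j+k_o$ for all $j$.
\end{theorem}

These results fall short of the full conjecture. They say nothing about products with odd spheres of small dimension other than circles. They also leave open the large dimensions which violate (a) or (b). We give no estimate for $N$.

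\subsection{Sources of the ideas}

Okutan and Yal\c{c}\i n \cite{oy} gather homology groups of nearby degrees into blocks, and so do we. The use of Steenrod operations to understand localised equivariant cohomology goes back to Dwyer and Wilkerson \cite{dw}. The moment conditions below are an approximate form of the Herzog--K\"uhl equations \cite{hk}. Deducing that a polynomial is cyclotomic from the slow growth of its reciprocal is familiar from the theory of complete intersections and elliptic spaces. Circle factors are removed by a lattice argument of the kind used in \cite{abe,abr}.

\subsection{Outline}

Let $E=(\Z/p)^r$ act freely on $X\simeq W$. The Borel spectral sequence starts from
\[ \F[t_1,\dots,t_r]\otimes\textstyle\bigwedge(u_1,\dots,u_r)\otimes H^*(W), \]
and all but a finite part of it cancels. If the exterior classes were absent, we could compare the even and odd parts. The Poincar\'e series of the polynomial ring has a pole of order $r$ at $-1$, and that of $W$ has a zero of order only $k_o$. For large spheres this would force $r\le k_o$. However, the exterior classes cancel the pole.

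We use the Milnor operations to remove the exterior classes, at the cost of an error of lower order. For this purpose we cut the stable homotopy type of $X$ into {\sl clusters} of cells of nearly equal dimension. Each cluster has an integer invariant, its {\sl Euler number}, which behaves like the Euler characteristic of a fixed point set. These integers are the coefficients of a Laurent polynomial $F$.

\subsection{The main argument}

Section \ref{s:red} deduces the theorems from three facts about $F$.
\begin{itemize}
\item Modulo $p$, it is the signed Poincar\'e polynomial of $X$ (Section \ref{s:euler}).
\item Its moments of order less than $r$ are small (Section \ref{s:mom}).
\item It is a product of cyclotomic polynomials in monomials (Section \ref{s:cyc}).
\end{itemize}
The first and third facts produce a large moment of order at most $k_o$. The second then gives $r\le k_o$.

\section{Preliminary definitions}

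\subsection{Finite systems}

\begin{notation}
Fix an odd prime $p$ and a group $E=(\Z/p)^r$ with $r\ge1$. Cohomology has coefficients in $\F$. We write $H^*(BE)=R\otimes\bigwedge(u_1,\dots,u_r)$, where $R=\F[t_1,\dots,t_r]$ and $t_i$ is the Bockstein of $u_i$.

Let $\bS$ be the Postnikov truncation of the sphere spectrum in degrees at most $4p^r$. It is a commutative ring spectrum, and $H\F$ is an $\bS$-algebra. We work in the $\infty$-category of $\bS$-modules, and write $\otimes$ for its smash product. For a space $X$, put $\bS[X]=\bS\wedge X_+$.
\end{notation}

The ring $\bS$ is used because its homotopy groups are bounded above, yet it retains the Milnor operations that we need.

\begin{definition}{\sl A finite system}

A {\sl finite system} on a connected space $B$ is a local system $M$ of $\bS$-modules whose fibre is a finite cell module. Its cohomology is
\[ H^*(B;M)=[\colim_B M,\Sigma^*H\F]_{\bS}. \]
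We write $b(M)$ for the total dimension of the cohomology of the fibre, and $\chi(M)$ for the Euler characteristic of that cohomology.
\end{definition}

An $E$-space $X$ with the homotopy type of a finite complex gives a finite system $\bS[X]$ on $BE$. Its cohomology is the Borel cohomology of $X$.

For a finite system $M$ on $BE$, the cochain complex $C(M)=\Hom_{\bS}(M,H\F)$ lies in the bounded derived category $D^b(\F E)$ of finite modules. We have $C(M\otimes M')\cong C(M)\otimes C(M')$ and
\[ H^*(BE;M)=\Hom^*_{D^b(\F E)}(\F,C(M)). \]
The trivial module $\F$ is the only simple $\F E$-module. So $C(M)$ is built from $b(M)$ shifted copies of $\F$, and $H^*(BE;M)$ is finitely generated over $R$.

\subsection{Primitive classes}

Let $Q_0,\dots,Q_{r-1}$ be the Milnor operations \cite{milnor}. They are anticommuting derivations of square zero, $Q_j$ has degree $2p^j-1$, and
\[ Q_ju_i=t_i^{p^j},\qquad Q_jt_i=0. \]

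These operations act naturally on $H^*(BE;M)$. Indeed, let $A$ be a connective $\bS$-module. The fibre of the multiplication $\bS\wedge A\to A$ has no homotopy below degree $4p^r+2$. Hence, for $i\le4p^r$, homotopy classes of $\bS$-linear maps $A\to\Sigma^iH\F$ are the same as homotopy classes of maps of spectra. Taking $A=H\F$ shows that the $Q_j$ are $\bS$-linear and keep their relations. Taking $A=H\F\wedge H\F$ shows that they obey the Leibniz rule for the action of $H^*(BE)$ on $H^*(BE;M)$.

Let $\Delta=\det(t_i^{p^j})$, a non-zero homogeneous element of $R$. Using the adjugate matrix, choose homogeneous $R$-linear combinations $D_i$ of the $Q_j$ with $D_i(u_l)=\delta_{il}\Delta$. As operators on $H^*(BE;M)$, the $D_i$ are $R$-linear, and
\begin{equation}\label{cliff}
D_iD_l+D_lD_i=0,\qquad D_iu_l+u_lD_i=\delta_{il}\Delta .
\end{equation}

\begin{definition}{\sl Primitive classes and the Euler number}

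A class in $H^*(BE;M)$ is {\sl primitive} if every $D_i$ kills it. The primitive classes form a finitely generated graded $R$-module $P^*(M)$. The {\sl Euler number} of $M$ is
\[ e(M)=\rank_R P^{\rm even}(M)-\rank_R P^{\rm odd}(M). \]
\end{definition}

For example, $P^*(\bS)=R$, so $e(\bS)=1$. Also $e(\Sigma M)=-e(M)$.

\begin{lemma}\label{almost}
A cofibre sequence of finite systems on $BE$ gives a complex
\[ \cdots\to P^i(M'')\to P^i(M)\to P^i(M')\to P^{i+1}(M'')\to\cdots \]
whose homology is killed by $\Delta^r$.
\end{lemma}

\begin{proof}
Put $\pi=(D_1u_1)\cdots(D_ru_r)$. By \eqref{cliff}, $\pi$ takes every class to a primitive class, and acts on primitive classes as $\Delta^r$. It commutes, up to sign, with the maps in the long exact cohomology sequence. If a primitive class $x$ maps to zero, then it is the image of some class $x'$. So $\Delta^rx$ is the image of the primitive class $\pm\pi x'$.
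\end{proof}

\subsection{Clusters}

We will argue by contradiction, using a sequence of actions. Fix a connected finite complex $Y$, which is a point in Theorem \ref{main}. Suppose that for $\nu=1,2,\dots$ we have a finite-dimensional free $E$-complex
\[ X_\nu\simeq Y\times S^{n_1(\nu)}\times\cdots\times S^{n_k(\nu)}, \]
and that each $n_i(\nu)\to\infty$. We usually suppress $\nu$ and assume it is large. Constants implied by $O(\cdot)$ do not depend on $\nu$.

By a diagonal argument, pass to a subsequence with two properties. The parity of each $n_i$ is constant. For each $a\in\Z^k$, the integer $\sum a_in_i$ is eventually constant, or tends to $+\infty$, or tends to $-\infty$.

\begin{definition}{\sl Weights}

The group of {\sl weights} $\L$ is the quotient of $\Z^k$ by the subgroup of those $a$ for which $\sum a_in_i$ is eventually constant. Let $\l_i\in\L$ be the image of the $i$-th basis vector.

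The group $\L$ is torsion free, so the quotient map has a linear section $\sigma$. The {\sl degree} of a weight $\l$ is $d(\l)=\sum_i\sigma(\l)_in_i$.
\end{definition}

For each $\nu$ the degree is a homomorphism $\L\to\Z$. We have $d(\l_i)=n_i+O(1)$, and $|d(\l)|\to\infty$ for each $\l\ne0$.

\begin{definition}{\sl Clusters}

A sequence of finite systems $M$ is {\sl clustered} if the fibres have cell structures with boundedly many cells, each of dimension $d(\l)+O(1)$, where $\l$ ranges over a fixed finite set. As $\bS$ is truncated, the homotopy groups of the fibre then lie in windows of bounded width around the numbers $d(\l)$. These windows are far apart. The {\sl cluster} $M_\l$ is the fibrewise Postnikov section of $M$ in the window around $d(\l)$.
\end{definition}

Attaching maps from a higher window to a lower one are null, for reasons of connectivity. So the fibre of $M$ is the direct sum of the fibres of its clusters, and each cluster is a finite system. The system $M$ itself need not split, but it has a finite filtration whose layers are its clusters.

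Taking a cluster commutes with pullback. It preserves cofibre sequences of clustered systems, since the long exact sequence of homotopy groups breaks up into windows. The cluster $(M\otimes M')_\l$ is filtered by the systems $M_\mu\otimes M'_{\mu'}$ with $\mu+\mu'=\l$.

Now take $M=\bS[X]$. After shifting by $d(\l)$, the complex $C(M_\l)$ has cohomology of bounded dimension in a bounded range of degrees. There are only finitely many such objects in $D^b(\F E)$, because the relevant Ext groups are finite. On each of the resulting $H^*(BE)$-modules there are only finitely many possible actions of the $Q_j$, because these are determined on generators. So we may pass to a further subsequence along which each shifted module $H^{*+d(\l)}(BE;M_\l)$, with its Milnor operations, is independent of $\nu$. We call such a sequence {\sl sorted}.

\begin{definition}{\sl The cluster polynomial}

For a sorted sequence, the Euler numbers $e_\l=e(M_\l)$ do not depend on $\nu$. The {\sl cluster polynomial} is
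\[ F=\sum_\l e_\l\,y^\l\in\Z[\L]. \]
Its {\sl $q$-th moment} is $m_q=\sum_\l e_\l\,d(\l)^q$, which does depend on $\nu$.
\end{definition}

\section{Reduction to three lemmas}\label{s:red}

Here we deduce the results of the introduction from the following statements about a sorted sequence. They are proved in Sections \ref{s:euler}, \ref{s:mom} and \ref{s:cyc}.

\begin{lemma}\label{A}
$F\equiv\chi(Y)\prod_{i=1}^k\bigl(1+(-1)^{n_i}y^{\l_i}\bigr)\pmod p$.
\end{lemma}

\begin{lemma}\label{B}
If $0\le q<r$, then $m_q=O(n^{q-1})$.
\end{lemma}

\begin{lemma}\label{C}
Suppose that $Y$ is a point. Up to a sign and a monomial, $F$ is a product of factors $\Phi_m(y^\mu)$, where $\Phi_m$ is the $m$-th cyclotomic polynomial and $\mu$ is an indivisible element of $\L$. At most $k$ of the factors have $m=1$.
\end{lemma}

We begin by removing the circles.

\begin{lemma}\label{circles}
If $Z$ is a simply connected finite complex and $p$ is odd, then $\frk_p(T^j\times Z)=j+\frk_pZ$.
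\end{lemma}

\begin{proof}
Product actions give one inequality. For the other, let $E$ act freely on $X\simeq T^j\times Z$. Then $\Gamma=\pi_1(X/E)$ is an extension of $E$ by the lattice $A=\Z^j$. Suppose that $A\otimes\Q$ has $j_0$ trivial and $j_1$ non-trivial irreducible summands, so that $j=j_0+(p-1)j_1$. The kernel $E_0$ of the action on $A$ has corank at most $j_1$ in $E$.

Filter $A$ by pure invariant sublattices with rationally irreducible quotients. Each quotient is $\Z$, or a rank one lattice over $\Z[e^{2\pi i/p}]$. In either case its reduction modulo $p$ has a one-dimensional space of invariants. Hence $\dim(A/p)^E\le j_0+j_1$.

The extension class restricts to an $E$-invariant element of $H^2(E_0;A)=\Hom(E_0,A/p)$. This is a homomorphism with values in $(A/p)^E$. Its kernel has corank at most $j_0+2j_1\le j$ in $E$, and the extension splits over it. So $\Gamma$ contains an elementary abelian $p$-group of rank at least $r-j$. This group acts freely on the universal cover of $X$, which is homotopy equivalent to $Z$.
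\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{circles} we may take $j=0$. Suppose the theorem is false, and choose a counterexample $X_\nu$ for $N=\nu$. After passing to a subsequence and to subgroups, we may assume that $k_o$ is constant, that $r=k_o+1$, and that the sequence is sorted. Since $\Phi_m(1)\ne0$ for $m>1$, Lemma \ref{C} gives
\begin{equation}\label{fact}
F=F_0\prod_{l=1}^q(1-y^{\mu_l}),\qquad F_0(1)\ne0,\qquad q\le k,
\end{equation}
with each $\mu_l$ indivisible.

\step{1}{The inequality $q\le k_o$}%
Let $\ord$ denote the order of vanishing at $y=1$ in the Laurent ring $\F[\L]$. If $\mu$ is indivisible, then $\ord\Phi_m(y^\mu)$ is $1$ for $m=1$, is $p^{v-1}(p-1)$ for $m=p^v>1$, and is zero otherwise. Hence
\[ \ord F\ge q,\qquad \ord F\equiv q\pmod{p-1}. \]
Let $p^{v_i}$ be the largest power of $p$ which divides $\l_i$ in $\L$. As $p$ is odd, the factors $1+y^{\l_i}$ have order zero. So Lemma \ref{A} gives
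\[ \ord F=\sum_{n_i\text{ odd}}p^{v_i}. \]
In particular $q\equiv k_o\pmod{p-1}$.

If $k_e\le p-2$, then $q\le k<k_o+p-1$, and so $q\le k_o$. Otherwise the second alternative of (b) holds. If $n_i$ were odd and $v_i>0$, then $n_i-p\sum_l a_ln_l$ would be eventually constant for some fixed $a\in\Z^k$, contrary to (b). So $\ord F=k_o$, and again $q\le k_o$.

\step{2}{The weights $\mu_l$ have large degree}%
The element $1-y^{\mu_l}$ is prime in $\F[\L]$, since the quotient by it is the Laurent ring $\F[\L/\Z\mu_l]$. By Lemma \ref{A} it divides one of the factors $1\pm y^{\l_i}$. Evaluating at $y=1$ shows that $n_i$ is odd. Then $\l_i$ is a non-zero multiple of $\mu_l$. By (a), there is a constant $c>0$ such that
\[ |d(\mu_l)|\ge c\,\nu\,n^{1-1/k_o}. \]

\step{3}{A large moment}%
The moment $m_q$ is the $q$-th derivative at $s=0$ of the function obtained from $F$ by putting $y^\l=\exp(s\,d(\l))$. So \eqref{fact} gives
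\[ |m_q|=q!\,|F_0(1)|\prod_{l=1}^q|d(\mu_l)|. \]
If $q=0$, this is a non-zero constant. If $1\le q\le k_o$, it is at least $c^q\nu\,n^{q-1}$. In both cases $m_q$ is not $O(n^{q-1})$. Since $q<r$, this contradicts Lemma \ref{B}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The lower bounds on the $n_i$ in Theorem \ref{main} hold on a set of density one. They also hold when $n$ is large and every $n_i$ exceeds a fixed positive multiple of $n$. Condition (b) fails only within a bounded distance of finitely many hyperplanes. This proves (1) and (3).

For (2), suppose that every $n_i\ge(1-\epsilon)n$ and every $|a_l|\le N$. The integer $1-p\sum a_l$ is non-zero, so
\[ \Bigl|n_i-p\sum a_ln_l\Bigr|\ge n-\epsilon n(1+pkN). \]
For small enough $\epsilon$ this is at least $n/2$, and (b) holds for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Again we may take $j=0$. Call $\mathbf n=(n_1,\dots,n_k)$ {\sl bad} if $\frk_p(Y\times W)>k_o$. Let $\Omega$ be the set of limits of $\mathbf n/|\mathbf n|$ along sequences of bad vectors which tend to infinity. This is a closed subset of the unit sphere. If it has measure zero, then it has neighbourhoods of arbitrarily small measure, and the bad vectors have density zero. It therefore suffices to show that every $x\in\Omega$ is a zero of some non-zero homogeneous polynomial with integer coefficients.

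Suppose that $x$ is not. Choose a sorted sequence of actions with $r=k_o+1$ and $\mathbf n/|\mathbf n|\to x$. Then $\L=\Z^k$ and $d(\l)=\l\cdot\mathbf n$. Expand $F$ in powers of the variables $y_i-1$, where $y_i=y^{\l_i}$. Let $G$ be the lowest non-zero homogeneous term, and let $q$ be its degree. By Lemma \ref{A} the term of degree $k_o$ is non-zero modulo $p$, so $q\le k_o<r$. As in Step 3, $m_q=q!\,G(\mathbf n)$. Lemma \ref{B} now gives $G(x)=0$, a contradiction.
\end{proof}

\section{Euler numbers}\label{s:euler}

The aim of this section is Lemma \ref{A}. It follows from the last part of the next proposition, whose other parts are needed in Section \ref{s:cyc}.

\begin{proposition}\label{euler}
For finite systems on $BE$:
\begin{enumerate}
\item $e$ is additive in cofibre sequences;
\item $|e(M)|\le b(M)$;
\item $e(M\otimes M')=e(M)e(M')$;
\item $e(M)\equiv\chi(M)\pmod p$.
\end{enumerate}
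\end{proposition}

\begin{proof}
Let $K$ be the graded field obtained by inverting all non-zero homogeneous elements of $R$. It is concentrated in even degrees. The complex in Lemma \ref{almost} becomes exact after tensoring with $K$, which proves (1).

By \eqref{cliff}, the operators $u_i$ and $\Delta^{-1}D_i$ satisfy the relations of the split Clifford algebra over $K$. This is the endomorphism algebra of $K\otimes\bigwedge(u_1,\dots,u_r)$, so every graded module over it is a sum of shifts of that module. Therefore multiplication is an isomorphism
\begin{equation}\label{free}
\textstyle\bigwedge(u_1,\dots,u_r)\otimes\bigl(K\otimes_RP^*(M)\bigr)\longrightarrow K\otimes_RH^*(BE;M).
\end{equation}
As $C(M)$ is built from $b(M)$ shifts of $\F$, the right side has dimension at most $2^rb(M)$ over $K$. So $P^*(M)$ has rank at most $b(M)$, which proves (2).

Let $\mathcal D$ be the central localisation of $D^b(\F E)$ at the non-zero homogeneous elements of $R$. It has the same objects, and its graded morphism groups are obtained by applying $K\otimes_R-$. It is tensor triangulated, and the localisation is a tensor functor \cite[Section 3]{balmer}.

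Choose a homogeneous basis for $K\otimes_RP^*(M)$. This gives a morphism $V\to C(M)$ in $\mathcal D$, where $V$ is a sum of shifts of $\F$ with Euler characteristic $e(M)$. By \eqref{free}, it induces an isomorphism on $\Hom^*_{\mathcal D}(\F,-)$. Since $\F$ generates $\mathcal D$, it is an isomorphism.

Thus $C(M)\cong V$, and likewise $C(M')\cong V'$, so $C(M\otimes M')\cong V\otimes V'$. The numbers of even and odd generators of a graded free module over $K\otimes_RH^*(BE)$ are well defined, so (3) follows. Finally, isomorphic dualisable objects have the same categorical dimension. The dimensions of $C(M)$ and $V$ are the images of $\chi(M)$ and $e(M)$ in $\F\subset\Hom_{\mathcal D}(\F,\F)$. This proves (4).
\end{proof}

\begin{proof}[Proof of Lemma \ref{A}]
Let $x_i$ generate the top cohomology of the $i$-th sphere. The cohomology of the fibre of $M_\l$ is the sum of the spaces $H^*(Y)\cdot\prod_{i\in I}x_i$, over the subsets $I$ with $\sum_{i\in I}\l_i=\l$. So $\sum_\l\chi(M_\l)y^\l$ is the right side of the stated congruence. Now apply Proposition \ref{euler}(4).
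\end{proof}

\section{The low moments are small}\label{s:mom}

We now prove Lemma \ref{B}. This is where freeness of the action is used. We first bound the failure of exactness in Lemma \ref{almost}.

\begin{lemma}\label{torsion}
Let $L$ be a finitely generated graded $R$-module. There is a constant $c$ such that, for every $x\ge1$, every graded subquotient of $L$ killed by $\Delta^r$ has total dimension at most $cx^{r-1}$ in degrees at most $x$.
\end{lemma}

\begin{proof}
Such a module is a quotient of $A/\Delta^rA$ for some graded submodule $A\subset L$. Let $\delta$ be the degree of $\Delta^r$, and let $L'$ be the kernel of $\Delta^r$ on $L$. Then
\[ \dim(A/\Delta^rA)^{\le x}=\dim A^{\le x}-\dim A^{\le x-\delta}+\dim(A\cap L')^{\le x-\delta}
\le\sum_{x-\delta<i\le x}\dim L^i+\dim(L')^{\le x}. \]
The first term on the right is $O(x^{r-1})$. So is the second, since $L'$ is finitely generated over $R/\Delta^r$, which has Krull dimension $r-1$. Neither term depends on $A$.
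\end{proof}

\begin{proof}[Proof of Lemma \ref{B}]
For a finite system $A$ on $BE$, put
\[ h(A,x)=\sum_{i\le x}(-1)^i\dim P^i(A). \]
Let $M=\bS[X]$. Throughout the proof, $x$ is an integer with $(k+1)n\le x\le(k+r+1)n$.

\step{1}{The function $h$ is nearly additive}%
Let $A$ be a cluster of $M$, or a stage of the filtration of $M$ by clusters. Then $H^*(BE;A)$ has a filtration of bounded length whose factors are subquotients of the modules $H^*(BE;M_\l)$. These are fixed modules, shifted by $d(\l)$. Two estimates follow. First, $\dim H^i(BE;A)=O(n^{r-1})$ for $i\le x+1$. Second, by Lemma \ref{torsion}, any subquotient of $H^*(BE;A)$ killed by $\Delta^r$ has total dimension $O(n^{r-1})$ in degrees at most $x+1$.

For each cofibre sequence of the filtration, take the Euler characteristic of the complex in Lemma \ref{almost}, cut off after degree $x$. The first estimate controls the term where the complex is cut. The second controls the homology elsewhere. Adding the results gives
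\[ h(M,x)=\sum_\l h(M_\l,x)+O(n^{r-1}). \]

\step{2}{The contribution of a cluster}%
The module $P^*(M_\l)$ is a fixed finitely generated $R$-module, shifted by $d(\l)$. The generators of $R$ have degree two. Applying Hilbert's theorem to the even and odd parts, we obtain
\[ h(M_\l,x)=e_\l\,\frac{(x-d(\l))^r}{2^r\,r!}+O(n^{r-1}). \]

\step{3}{The total is constant}%
As the action is free, $H^*(BE;M)=H^*(X/E)$. Let $\ell$ be the top degree in which this is non-zero; it exists because $X$ is finite-dimensional. Every finite $\F E$-module is filtered by trivial modules, so $H^{\ell+1}(X/E;-)$ vanishes on such modules. Hence the augmentation $\F E\to\F$ induces a surjection $H^\ell(X)\to H^\ell(X/E)$. It follows that $\ell\le\dim Y+kn$, and so $h(M,x)$ is independent of $x$ in our range.

\medskip
By these three steps, the polynomial
\[ g(\xi)=\sum_\l e_\l\bigl(\xi-d(\l)/n\bigr)^r \]
takes values within $O(1/n)$ of one another at the $r+1$ points $\xi=k+1,\dots,k+r+1$. By Lagrange interpolation, each of its non-constant coefficients is $O(1/n)$. For $q<r$, the coefficient of $\xi^{r-q}$ is $(-1)^q\binom rq m_q/n^q$. This proves the lemma.
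\end{proof}

\section{The cluster polynomial is cyclotomic}\label{s:cyc}

It remains to prove Lemma \ref{C}, so from now on $Y$ is a point. We bound the coefficients of $1/F$ by a cobar construction, and then apply the following theorem.

\begin{theorem}[Boyd \cite{boyd}]\label{boyd}
Let $G$ be a non-zero Laurent polynomial in several variables with integer coefficients. Suppose the average of $\log|G|$ over the unit torus is zero. Then, up to a sign and a monomial, $G$ is a product of cyclotomic polynomials evaluated at monomials.
\end{theorem}

Fix a homomorphism $\phi\colon\L\to\Z$ which is positive on every $\l_i$, for example the degree for one large value of $\nu$. Let $M=\bS[X]$. The map from $X$ to a point identifies $M_0$ with the constant system $\bS$, so $e_0=1$. Every other weight in $F$ has $\phi>0$. We may therefore define integers $c_\l$ and $b_\l$ by the formal expansions
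\[ \frac1F=\sum_{j\ge0}(1-F)^j=\sum_\l c_\l y^\l,\qquad \prod_{i=1}^k\frac1{1-y^{\l_i}}=\sum_\l b_\l y^\l . \]

\begin{proposition}\label{cobar}
$|c_\l|\le b_\l$ for every $\l$.
\end{proposition}

\begin{proof}
Fix $\l$, and fix an integer $s>|\phi(\l)|$. For large $\nu$ we construct a finite system $T$ on $BE$ with $e(T)=c_\l$ and $b(T)\le b_\l$. Proposition \ref{euler}(2) then gives the result.

\step{1}{A cobar construction over $X/E$}%
The bundle $(X\times X)/E\to X/E$ has fibre $X$, and the diagonal is a section. So the pullback of $M$ to $X/E$ splits as $\bS\oplus\bar M$. The clusters of $\bar M$ are the pullbacks of the $M_\mu$ with $\mu\ne0$.

Form the fibrewise cobar construction. This is the cosimplicial fibration with fibre $X^j$ in degree $j$. Its cofaces are given by diagonals and by the section, and its codegeneracies are projections. Apply $\bS[-]$ fibrewise, and let $U$ be the partial totalisation $\Tot_s$ of the result. Then $U$ has a finite filtration with layers
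\[ \Sigma^{-j}\bar M^{\otimes j},\qquad 0\le j\le s. \]
In particular $U$ is clustered. Its cluster $U_\l$ has a finite filtration whose layers are the pullbacks of the systems
\begin{equation}\label{layers}
\Sigma^{-j}M_{\mu_1}\otimes\cdots\otimes M_{\mu_j},\qquad \mu_1+\cdots+\mu_j=\l,\quad \mu_1,\dots,\mu_j\ne0.
\end{equation}
A non-zero system of this form has $j\le\phi(\l)<s$, so every one of them occurs.

\step{2}{The size of the fibre}%
Grade the ring $H^*(X)=\bigotimes_i\F[x_i]/(x_i^2)$ by giving $x_i$ weight $\l_i$. The filtration of $U$ gives a spectral sequence for the cohomology of the fibre of $U_\l$. Its first page is the weight $\l$ part of the normalised bar complex of $H^*(X)$. Its second page is therefore the weight $\l$ part of $\Tor^{H^*(X)}(\F,\F)$. For $\F[x_i]/(x_i^2)$, this Tor has one basis element in each of the weights $0,\l_i,2\l_i,\dots$. By the K\"unneth formula the second page has dimension $b_\l$. Hence $b(U_\l)\le b_\l$.

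\step{3}{Descent to $BE$}%
The system $U_\l$, and all the stages and layers of its filtration, have homotopy groups in a single window of bounded width $w$. The $\bS$-modules with homotopy in such a window have $w$-truncated mapping spaces. So the $\infty$-category of local systems of these modules depends only on the $(w+1)$-type of the base.

The map $X/E\to BE$ is an isomorphism on homotopy groups in degrees below $\min n_i$, and $\min n_i\to\infty$. For large $\nu$, therefore, $U_\l$ and its filtration are pulled back from a filtered finite system $T$ on $BE$. Pullback is exact, detects equivalences, and is fully faithful in the window. So the layers of $T$ are the systems \eqref{layers}.

By parts (1) and (3) of Proposition \ref{euler},
\[ e(T)=\sum(-1)^je_{\mu_1}\cdots e_{\mu_j}=c_\l, \]
where the sum is over the sequences in \eqref{layers}. By Step 2, $b(T)\le b_\l$.
\end{proof}

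\begin{proof}[Proof of Lemma \ref{C}]
For a point $\theta$ of the unit torus $\Hom(\L,S^1)$, consider the polynomial
\[ f_\theta(z)=\sum_\l e_\l\,\theta(\l)\,z^{\phi(\l)}. \]
It satisfies $f_\theta(0)=1$. By Proposition \ref{cobar}, the power series for $1/f_\theta$ converges for $|z|<1$, and there
\begin{equation}\label{lower}
|f_\theta(z)|\ge\prod_{i=1}^k\bigl(1-|z|^{\phi(\l_i)}\bigr).
\end{equation}
So $f_\theta$ has no zeros in the open unit disc. By Jensen's formula, $\log|f_\theta|$ has average zero on the unit circle. Averaging over $\theta$ shows that $\log|F|$ has average zero on the unit torus.

By Theorem \ref{boyd}, up to a sign and a monomial, $F$ is a product of factors $\Phi_m(y^\mu)$ with $\mu\ne0$. We may take each $\mu$ to be indivisible, because $\Phi_m(z^a)$ is a product of cyclotomic polynomials in $z$ for each $a\ge1$.

Finally, take $\theta=1$. Each factor with $m=1$ contributes a zero of $f_1$ at $z=1$. By \eqref{lower}, this zero has order at most $k$.
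\end{proof}

All three lemmas are now established, and with them Theorems \ref{main} and \ref{second}.

\end{document}
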